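\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand\les{\lesssim}
\newcommand\ges{\gtrsim}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand{\calE}{\mathcal E}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}

\newtheorem{theo}{Theorem}
\numberwithin{theo}{section}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{conjecture}[theo]{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title{The almost optimal multilinear restriction estimate for hypersurfaces with curvature: an elementary proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Bejenaru's $(n-1)$-linear restriction estimate for transversal hypersurfaces with curvature in $\R^n$. The Loomis--Whitney inequality is used to cover half of a level set by few Lipschitz graphs, and the Tomas--Stein argument is then run on these graphs. The proof uses neither polynomial partitioning nor any multilinear restriction or Kakeya theorem. It gives the $k$-linear estimate, up to the endpoint, for every $2\le k\le n-1$.
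\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$ and $1\le k\le n-1$. For $j=1,\dots,k$, let $U_j\subset\R^{n-1}$ be open and bounded, and let $S_j=\Sigma_j(U_j)$ be a piece of a smooth hypersurface in $\R^n$. We adopt the usual compactness convention: $\Sigma_j$ is a smooth embedding of a neighborhood of $\overline{U_j}$. The associated extension operators are
\[
\calE_jf(x)=\int_{U_j}e^{ix\cdot\Sigma_j(\xi)}f(\xi)\,d\xi ,
\]
and the $k$-linear restriction problem asks for the exponents $p$ such that
\begin{equation}\label{MRE}
\Big\|\prod_{j=1}^k\calE_jf_j\Big\|_{L^p(\R^n)}\le C(p)\prod_{j=1}^k\|f_j\|_{L^2(U_j)},\qquad \forall f_j\in L^2(U_j).
\end{equation}
Write $N_j(\zeta)$ for the unit normal to $S_j$ at $\zeta$. The hypersurfaces are transversal if, for some $\nu>0$ and all $\zeta_j\in S_j$,
\begin{equation}\label{trans}
|N_1(\zeta_1)\wedge\dots\wedge N_k(\zeta_k)|\ge\nu .
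\end{equation}
Under this hypothesis alone the critical exponent is $\frac2{k-1}$; see Bennett, Carbery and Tao \cite{BCT} and Tao \cite{Tao-ML}. With curvature more is expected; see Foschi and Klainerman \cite{FK} for $k=2$ and Bennett \cite{Ben} for larger $k$.

\begin{conjecture}\label{conj}
For transversal and suitably curved hypersurfaces, \eqref{MRE} holds whenever $p\ge p(k):=\frac{2(n+k)}{k(n+k-2)}$.
\end{conjecture}

The case $k=1$ is the Tomas--Stein theorem \cite{To,St}. Away from the endpoint, the case $k=2$ is due to Wolff \cite{Wo} for the cone and to Tao \cite{Tao-BP} for the paraboloid; more general surfaces are treated in \cite{Lee,Be2}. For $k\ge3$, Bejenaru \cite{Be3,Be4} handled a class of surfaces of conical type, and Guth \cite{Gu-II} proved a weaker, $k$-broad, estimate for the paraboloid.

Bejenaru \cite{Be6} then obtained the range $p>p(k)$ for $k=n-1$, under the following condition on the shape operators $S_{N(\zeta_l)}$. There is $\nu_1>0$ such that, for all $\zeta_j\in S_j$ and all $l\in\{1,\dots,k\}$,
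\begin{equation}\label{curva}
|N_1(\zeta_1)\wedge\dots\wedge N_k(\zeta_k)\wedge S_{N(\zeta_l)}v|\ge\nu_1|v|
\quad\text{whenever } v\perp N_1(\zeta_1),\dots,N_k(\zeta_k).
\end{equation}
His proof combines wave packets, repeated polynomial partitioning, a localized multilinear restriction theorem and an $\epsilon$-removal theorem. The last two come from \cite{Be5}, and the localized theorem was reproved in \cite{BDH}. Recently Bejenaru and Chan \cite{BC} revisited $k=n-1$ with degenerate curvature, and Temur \cite{Te} treated $k=n-2$. Both papers rely on the same four ingredients. We prove the following result without them.

\begin{theo}\label{mainT}
Let $1\le k\le n-1$, and suppose that $S_1,\dots,S_k$ satisfy \eqref{trans} and \eqref{curva}. Then \eqref{MRE} holds for all $p(k)<p\le\infty$.
\end{theo}

The case $k=n-1$ is the main result of \cite{Be6}, namely Theorem 1.2 there (where $\R^{n+1}$ is a misprint for $\R^n$). Nothing in our argument is special to this case, so we keep $k$ general. To our knowledge the cases $3\le k\le n-3$ are new. The endpoint $p=p(k)$ is not addressed.

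To explain the idea, let $X$ be a set of lattice points on which $|\calE_jf_j|\ge\lambda_j$ for every $j$. Suppose first that $S_2,\dots,S_k$ are flat. The Loomis--Whitney inequality then places half of $X$ on about $B=|X|^{2-k}(\lambda_2\cdots\lambda_k)^{-2}$ translates of the plane spanned by $N_2,\dots,N_k$. The Tomas--Stein argument in the remaining $n-k+1$ variables gives $\lambda_1^2|X|\les B^{2/(n-k+2)}$, and this yields the exponent $p(k)$ if $\lambda_1$ is the largest amplitude. We show that both steps survive for curved surfaces once the planes are replaced by Lipschitz graphs of small slope. The first step becomes a statement about finite sets (Lemma \ref{LW}). The second rests on a dispersive estimate between two such graphs (Proposition \ref{disp}).

Several ideas are borrowed. The splitting in Proposition \ref{TS} is that of Tomas \cite{To}. Applying Loomis--Whitney once per scale, with directions confined to very small caps, is the method of Guth's short proof of multilinear Kakeya \cite{Gu-short}; see also \cite{Be1}. Coverings by Lipschitz graphs in the spirit of the Erd\H{o}s--Szekeres theorem appear in \cite{ACP}. Energy estimates on transversal hypersurfaces, and the separate treatment of distant interactions, are central in \cite{Wo,Tao-BW,Tao-BP}. Lemma \ref{UP} is a relative of transverse equidistribution \cite{Gu-II} and of the localized estimates in \cite{Be1,Be5}, and its proof resembles the submultiplicativity argument in \cite{DJ}. Lemma \ref{comp} is a simple form of the sparse set idea of \cite{Tao-BR}. No result of these papers is assumed.

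Section \ref{tdg} puts the hypersurfaces in a normal form. Section \ref{comb} contains the covering argument and Section \ref{waves} the estimates for a single wave. They are combined in Section \ref{sma}.

\subsection{Notation}
Since $p=\infty$ is trivial, and $k=1$ is the Tomas--Stein theorem, we assume that $p<\infty$ and $k\ge2$. Set $d=n-k\ge1$. For a vector $x$, we write $x^{(j)}$ for $x$ with its $j$-th coordinate deleted. We split the physical and frequency variables as
\[
x=(t,s,y)\in\R\times\R^{k-1}\times\R^d,\qquad z=(t,y)\in\R^{d+1},\qquad \xi=(\alpha,\beta)\in\R^{k-1}\times\R^d ,
\]
and we also write $x=(s,z)$. The cardinality of $X$ is $|X|$. Constants in $\les$ may depend on the hypersurfaces and on the parameters $L,\epsilon,\delta,\kappa,c$ introduced below, but not on functions, lattice sets or scales. In an exponent, $O(\epsilon)$ is a quantity bounded by $C(n)\epsilon$.

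\subsection{Classical results used}
Besides Plancherel's theorem and integration by parts, we use three facts. The first is van der Corput's lemma for second derivatives \cite[Chapter VIII]{St}. The second is Schur's test: a matrix whose rows and columns have $\ell^1$ norm at most $A$ has $\ell^2$ operator norm at most $A$. The third is the Loomis--Whitney inequality \cite{LoWh}: for $F_1,\dots,F_k:\Z^{k-1}\to[0,\infty)$,
\begin{equation}\label{LWineq}
\sum_{u\in\Z^k}\prod_{j=1}^kF_j(u^{(j)})^{\frac1{k-1}}\le\prod_{j=1}^k\Big(\sum_{\Z^{k-1}} F_j\Big)^{\frac1{k-1}} .
\end{equation}

\section{Tools from differential geometry}\label{tdg}

Fix $p>p(k)$. It suffices to show that each point of $\overline{U_1}\times\dots\times\overline{U_k}$ has a product neighborhood such that \eqref{MRE} holds for functions supported in its factors. Indeed, by compactness we can then cut each $U_j$ into finitely many pieces so small that every product of pieces lies in such a neighborhood, and add up the estimates.

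Fix such a point, let $\zeta_j$ be its images and $N_j$ the normals there, and put $V=\mathrm{span}(N_1,\dots,N_k)^\perp$. Conditions \eqref{trans} and \eqref{curva} hold at this point by continuity. The left side of \eqref{curva} is at most the length of the projection of $S_{N(\zeta_l)}v$ onto $V$. Hence the second fundamental form of each hypersurface is nondegenerate on $V$.

Translate each hypersurface so that $\zeta_j=0$; this does not change $|\calE_jf|$. Then use $(\zeta\cdot N_1,\dots,\zeta\cdot N_k,\pi_V\zeta)$ as coordinates of the frequency $\zeta$, where $\pi_V$ is the orthogonal projection onto $V\cong\R^d$. This amounts to an invertible linear change of the variable $x$. Near the origin, the $j$-th hypersurface is now the graph of its $j$-th coordinate over the others. After reparametrizing,
\begin{equation}\label{normal}
\calE_jf(x)=\int e^{i(x^{(j)}\cdot\xi+x_j\varphi_j(\xi))}f(\xi)\,d\xi,\qquad
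\varphi_j(0)=0,\quad\nabla\varphi_j(0)=0,\quad\det\partial_\beta^2\varphi_j(0)\ne0 ,
\end{equation}
because $\partial_\beta^2\varphi_j(0)$ is, up to sign, the second fundamental form on $V$. From now on $\Sigma_j$ denotes this graph parametrization.

By the inverse function theorem, $\xi\mapsto(\alpha,\partial_\beta\varphi_j(\xi))$ is bi-Lipschitz near $0$. So there are $L\ge1$ and a ball $O_0$ about the origin on which, for every $j$,
\begin{align}
|\nabla\varphi_j(\xi)-\nabla\varphi_j(\xi')|&\le L|\xi-\xi'|,\label{upper}\\
|\xi-\xi'|&\le L\big(|\alpha-\alpha'|+|\partial_\beta\varphi_j(\xi)-\partial_\beta\varphi_j(\xi')|\big).\label{lower}
\end{align}
Shrinking $O_0$, we may also assume that the second derivative of each $\varphi_j$ in some fixed direction is bounded away from zero on $O_0$. This setup is invariant under simultaneous permutations of the $k$ hypersurfaces and of $x_1,\dots,x_k$.

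\section{Tools from combinatorics}\label{comb}

We call a set $Y\subset\Z^n$ a \emph{$\delta$-sheet} if
\[
|z-z'|\le\delta|s-s'|\qquad\text{for all }(s,z),(s',z')\in Y,
\]
and we call it \emph{$(j,\kappa)$-transversal} if
\[
|(x-x')^{(j)}|\ge\kappa|x-x'|\qquad\text{for all }x,x'\in Y .
\]
Thus a sheet is nearly parallel to the span of the basis vectors $e_2,\dots,e_k$, while a transversal set lies on a possibly steep Lipschitz graph over $e_j^\perp$.

\begin{lema}\label{LW}
For all $\epsilon,\delta>0$ there is $\kappa\in(0,1)$ with the following property. If $R\ge1$, then every $X\subset\Z^n\cap[0,R)^n$ contains a $\delta$-sheet $Y_1$ and $(j,\kappa)$-transversal sets $Y_j$, $2\le j\le k$, such that
\[
|X|^{k-1}\les R^\epsilon\,|Y_1|\,|Y_2|\cdots|Y_k| .
\]
\end{lema}

\begin{proof}
\emph{Step 1: an inequality for words.} Let $b\ge2$ be an integer and $\calA=\{0,\dots,b-1\}^n$. Let $W\subset\calA^J$ be a set of words of length $J$. For two distinct words, let $\Delta\in\Z^n\setminus\{0\}$ be the difference of their letters at the first place where they disagree. Let $M_1(W)$ be the largest size of a subset of $W$ in which every pair has $\Delta\in\mathrm{span}(e_2,\dots,e_k)$. For $2\le j\le k$, let $M_j(W)$ be the largest size of a subset in which no pair has $\Delta\in\R e_j$. We claim that
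\begin{equation}\label{words}
|W|^{k-1}\le M_1(W)M_2(W)\cdots M_k(W).
\end{equation}

We use induction on $J$, the case $J=0$ being trivial. For a letter $a=(s,z)\in\calA$, let $W_a\subset\calA^{J-1}$ consist of the tails of the words of $W$ that begin with $a$. Put
\[
G_j(a^{(j)})=\max_{a_j}M_j(W_a),\qquad 2\le j\le k .
\]
Sets admissible for $M_1$ in the various $W_a$ can be joined if their first letters share the same $z$. Sets admissible for $M_j$ can be joined if their first letters have distinct $a^{(j)}$. Therefore
\begin{equation}\label{join}
\sum_sM_1(W_{(s,z)})\le M_1(W)\quad\text{for each }z,\qquad\qquad\sum_{a^{(j)}}G_j(a^{(j)})\le M_j(W).
\end{equation}
Fix $z$, and let $H_j(z)$ be the sum of $G_j$ over its variables other than $z$. Use the induction hypothesis, and then apply \eqref{LWineq} with $(u_2,\dots,u_k)=s$ and with $u_1$ confined to one value. This gives
\[
\sum_s|W_{(s,z)}|\le\sum_s\Big(M_1(W_{(s,z)})\prod_{j=2}^kG_j(a^{(j)})\Big)^{\frac1{k-1}}
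\le M_1(W)^{\frac1{k-1}}\prod_{j=2}^kH_j(z)^{\frac1{k-1}} .
\]
Summing in $z$ by H\"older's inequality, and using $\sum_zH_j(z)\le M_j(W)$, we get \eqref{words}.

\emph{Step 2: from words to graphs.} Choose an integer $q\ge2$ with $\sqrt n\le\delta(q-1)$, and then $b$ with $q^{n(k-1)}\le b^\epsilon$. Let $J\ge0$ be least with $b^J\ge R$. Expanding coordinates in base $b$, most significant digit first, identifies $X$ with a subset of $\calA^J$. By pigeonholing, there is $W\subset X$ with $|W|\ge q^{-nJ}|X|$ such that, at each place, the letters of all words of $W$ are congruent modulo $q$.

If $x,x'\in W$ first disagree at the place of weight $b^l$, then
\[
x-x'=b^l(\Delta+u),\qquad\Delta\in q\Z^n\setminus\{0\},\qquad|\Delta|_\infty\le b-1,\qquad|u|_\infty<1 .
\]
When $\Delta\in\mathrm{span}(e_2,\dots,e_k)$, we have $|s-s'|\ge(q-1)b^l$ and $|z-z'|\le\sqrt n\,b^l$. So a set realizing $M_1(W)$ is a $\delta$-sheet. When $\Delta\notin\R e_j$, we have $|(x-x')^{(j)}|\ge b^l$ and $|x-x'|\le\sqrt n\,b^{l+1}$. So a set realizing $M_j(W)$ is $(j,\kappa)$-transversal with $\kappa=(b\sqrt n)^{-1}$. Since $|X|^{k-1}\le b^{\epsilon J}|W|^{k-1}\le(bR)^\epsilon|W|^{k-1}$, the lemma follows from \eqref{words}.
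\end{proof}

\begin{coro}\label{cover}
In the setting of Lemma \ref{LW}, suppose that $X\neq\emptyset$ and that, for $2\le j\le k$, each $(j,\kappa)$-transversal subset of $X$ has at most $D_j$ points. Then some subset containing at least half of $X$ is a disjoint union of $B$ nonempty $\delta$-sheets, where
\[
B\les R^\epsilon|X|^{2-k}D_2\cdots D_k .
\]
\end{coro}

\begin{proof}
As long as more than half of $X$ remains, Lemma \ref{LW} lets us remove from the remainder a sheet with $\ges R^{-\epsilon}|X|^{k-1}(D_2\cdots D_k)^{-1}$ points. The removed sheets have at most $|X|$ points in total.
\end{proof}

\section{Waves on Lipschitz graphs}\label{waves}

\subsection{An uncertainty principle}
Write $\zeta=(\alpha,\omega)\in\R^{k-1}\times\R^{d+1}$ for the frequency dual to $x=(s,z)$, and $\Lambda_\sigma$ for the closed $\sigma$-neighborhood of a set $\Lambda$. In each dimension up to $n$, fix a Schwartz function $\eta$ with Fourier support in the unit ball and with $|\eta|\ge1$ on $B(0,n)$.

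\begin{lema}\label{UP}
Let $0<\epsilon<1$ and $L'\ge1$, and let $\delta>0$ be small enough in terms of $n,\epsilon,L'$. Suppose that $0<\mu\le1$ and that $\Lambda\subset B(0,1)\subset\R^n$ satisfies
\begin{equation}\label{graph}
|\zeta-\zeta'|\le L'(|\alpha-\alpha'|+\mu)\qquad\text{for all }\zeta,\zeta'\in\Lambda .
\end{equation}
If $Y$ is a $\delta$-sheet and $v\in L^2(\R^n)$ has Fourier support in $\Lambda_\mu$, then
\[
\sum_{x\in Y}|v(x)|^2\le C(n,\epsilon,L',\delta)\,\mu^{d+1-\epsilon}\|v\|_{L^2}^2 .
\]
\end{lema}

\begin{proof}
For $\sigma\ge\mu$, let $A(\sigma)$ be the best constant in $\sum_Y|v|^2\le A(\sigma)\|v\|_{L^2}^2$ for $v$ with Fourier support in $\Lambda_\sigma$. Such a $v$ is reproduced by convolution with a Schwartz function depending only on $\sigma$. Since $Y\subset\Z^n$, Cauchy--Schwarz gives $A(\sigma)\le C(n,\sigma)$. We claim that
\begin{equation}\label{rec}
A(\sigma)\le C\delta^{d+1}A(3\sigma/\delta).
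\end{equation}
Here and in the rest of this proof, $C$ depends only on $n$ and $L'$.

Tile $\R^{k-1}$ by cubes of side $\sigma^{-1}$, and split $Y$ into pieces $Q$ according to the cube containing $s$. Pick $(s_Q,z_Q)$ in each nonempty piece, and set
\[
u_Q=\eta\big(\sigma(s-s_Q)\big)\,v,\qquad v_Q=\eta\big(\sigma(z-z_Q)/\delta\big)\,u_Q .
\]
Because $Y$ is a $\delta$-sheet, $|v_Q|\ge|v|$ on $Q$. The Fourier supports of $u_Q$ and $v_Q$ lie in $\Lambda_{2\sigma}$ and $\Lambda_{3\sigma/\delta}$ respectively. By \eqref{graph}, each slice $\{\omega:(\alpha,\omega)\in\Lambda_{2\sigma}\}$ has diameter at most $9L'\sigma$. Plancherel in $s$ and Cauchy--Schwarz in $\omega$ therefore give
\[
\sup_z\int|u_Q(s,z)|^2\,ds\le C\sigma^{d+1}\|u_Q\|_{L^2}^2 .
\]
Integrating in $z$, we get $\|v_Q\|_{L^2}^2\le C\delta^{d+1}\|u_Q\|_{L^2}^2$. Also $\sum_Q\|u_Q\|_{L^2}^2\le C\|v\|_{L^2}^2$. Since $\sum_Y|v|^2\le A(3\sigma/\delta)\sum_Q\|v_Q\|_{L^2}^2$, this proves \eqref{rec}.

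Take $\delta<1$ so small that $C\delta^{d+1}\le(\delta/3)^{d+1-\epsilon}$, and let $J\ge0$ be least with $(\delta/3)^J\le\mu$. Iterating \eqref{rec} $J$ times yields $A(\mu)\le\mu^{d+1-\epsilon}A(3/\delta)$.
\end{proof}

\subsection{Parameters and energy estimates}\label{param}
Recall that $L$ was fixed in Section \ref{tdg}. The other parameters are chosen in the following order:
\begin{itemize}
\item $\epsilon>0$ is small in terms of $n$ and $p$;
\item $\delta\le(32L^2)^{-1}$ is small enough for Lemma \ref{UP} with $L'=512L$;
\item $\kappa$ is given by Lemma \ref{LW};
\item $c\in(0,\frac14)$ is such that $O:=B(0,2c)\subset O_0$ and $|\nabla\varphi_j|\le\kappa/2$ on $O$ for all $j$.
\end{itemize}
We will prove \eqref{MRE} for functions supported in $B(0,c)$. From now on a sheet means a $\delta$-sheet.

Fix a radial $\psi\in C_c^\infty(O)$ with $0\le\psi\le1$ and $\psi=1$ on $B(0,c)$, and let $K_j=\calE_j\psi$. Van der Corput's lemma when $|x_j|\ge|x^{(j)}|$, and integration by parts otherwise, give
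\begin{equation}\label{dec}
|K_j(x)|\les(1+|x|)^{-\frac12}.
\end{equation}
For finite $X\subset\Z^n$, let $\gamma_j(X)$ be the operator norm of the matrix $(K_j(x-x'))_{x,x'\in X}$. This matrix is $TT^*$, where $Tf=\calE_j(\psi^{1/2}f)|_X$. Hence $\gamma_j$ is subadditive in $X$, and
\begin{equation}\label{TT}
\sum_{x\in X}|\calE_jf(x)|^2\le\gamma_j(X)\|f\|_{L^2}^2\qquad\text{if $f$ is supported in }B(0,c).
\end{equation}

\begin{lema}\label{energy}
Let $Y\subset\Z^n$ be finite.

i) If $Y$ is $(j,\kappa)$-transversal, then $\gamma_j(Y)\les1$.

ii) If $t$ takes at most $r$ values on $Y$, then $\gamma_1(Y)\les r$.
\end{lema}

\begin{proof}
i) Let $w$ be the difference of two points of $Y$. The gradient of the phase of $K_j(w)$ satisfies $|w^{(j)}+w_j\nabla\varphi_j|\ge\kappa|w|/2$ on $O$. Thus $|K_j(w)|\les(1+|w|)^{-n-1}$, and Schur's test applies.

ii) A set on which $t$ is constant is $(1,\kappa)$-transversal. Use i) and subadditivity.
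\end{proof}

\subsection{The dispersive estimate}
In this subsection we drop the index $j=1$. For finitely supported $g,h$ on $\Z^n$, put $\tilde g(\xi)=\sum_xg(x)e^{ix\cdot\Sigma(\xi)}$ and
\[
\calB(g,h)=\sum_{x,x'}g(x)\overline{h(x')}K(x-x')=\int\tilde g\,\overline{\tilde h}\,\psi\,d\xi .
\]

\begin{prop}\label{disp}
Let $r\ge1$, and let $Y,Y'$ be finite sheets such that $r\le|t-t'|\le4r$ for all $x\in Y$ and $x'\in Y'$. If $g$ is supported in $Y$ and $h$ in $Y'$, then
\[
|\calB(g,h)|\les r^{-\frac d2+O(\epsilon)}\|g\|_{\ell^2}\|h\|_{\ell^2}.
\]
\end{prop}

\begin{proof}
Set $\rho=r^{\frac12+\epsilon}$ and $\mu=\rho/r\le1$. Tile $\R^{k-1}$ by cubes of diameter $\rho$. Split $Y$ into pieces $Q$, and $Y'$ into pieces $Q'$, according to the cube containing $s$. Each piece has diameter at most $2\rho$. Choose points $x_Q\in Q$ and $x_{Q'}\in Q'$, and let $g_Q,h_{Q'}$ be the restrictions of $g,h$. For $w=(t,s,y)$ write
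\[
P_\xi w=\nabla_\xi\big(w\cdot\Sigma(\xi)\big)=(s,y)+t\nabla\varphi(\xi),
\]
so that $|P_\xi w|\le2|w|$ for $\xi\in O$. Define
\[
\Omega_{QQ'}=\{\xi\in O:|P_\xi(x_Q-x_{Q'})|\le32\rho\}.
\]

\emph{Step 1: only $\Omega_{QQ'}$ contributes.} Let $0\le\chi\le1$ be smooth, equal to $1$ on $B(0,16)$ and supported in $B(0,32)$. Put $\chi_{QQ'}(\xi)=\chi(P_\xi(x_Q-x_{Q'})/\rho)$. Let $w=x-x'$ with $x\in Q$ and $x'\in Q'$. On the support of $\psi(1-\chi_{QQ'})$ we have
\[
|P_\xi w|\ge\max(8\rho,\,|w|-8r),\qquad\text{and hence}\qquad\mu|P_\xi w|\ges|w|^{2\epsilon}.
\]
The derivatives of order $l$ of this amplitude are $O(\mu^{-l})$. For $l\ge1$, those of $P_\xi w$ are $O(r)=O(\mu^{-l}|P_\xi w|)$. Each integration by parts therefore gains a factor $|w|^{-2\epsilon}$, and so
\[
\Big|\int e^{iw\cdot\Sigma(\xi)}\psi\,(1-\chi_{QQ'})\,d\xi\Big|\les|w|^{-2n}.
\]
Since $|w|\ge r$, Schur's test gives
\[
|\calB(g,h)|\les\sum_{Q,Q'}\int_{\Omega_{QQ'}}|\tilde g_Q|\,|\tilde h_{Q'}|\,d\xi+r^{-n}\|g\|_{\ell^2}\|h\|_{\ell^2}.
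\]
By Cauchy--Schwarz and the symmetry between $Y$ and $Y'$, it remains to show that, for each fixed $Q$,
\begin{equation}\label{goal}
\sum_{Q'}\int_{\Omega_{QQ'}}|\tilde g_Q|^2\,d\xi\les r^{-\frac d2+O(\epsilon)}\|g_Q\|_{\ell^2}^2 .
\end{equation}

\emph{Step 2: the sets $\Omega_{QQ'}$ lie near one Lipschitz graph.} Let $\xi_1\in\Omega_{QQ_1'}$ and $\xi_2\in\Omega_{QQ_2'}$. Put $w_l=x_Q-x_{Q_l'}$ for $l=1,2$, and let $t_1$ be the first coordinate of $w_1$, so that $r\le|t_1|\le4r$. Write $w_1-w_2=(t,s,y)$. Since $Y'$ is a sheet, $|(t,y)|\le\delta|s|$. The vector
\[
P_{\xi_1}w_1-P_{\xi_2}w_2=t_1\big(\nabla\varphi(\xi_1)-\nabla\varphi(\xi_2)\big)+(s,y)+t\nabla\varphi(\xi_2)
\]
has length at most $64\rho$. Therefore
\begin{equation}\label{geo}
\big|t_1\big(\nabla\varphi(\xi_1)-\nabla\varphi(\xi_2)\big)+(s,0)\big|\le2\delta|s|+64\rho .
\end{equation}
From this and \eqref{upper},
\begin{equation}\label{sbound}
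|s|\le8Lr|\xi_1-\xi_2|+128\rho .
\end{equation}
Taking $\xi_1=\xi_2$ shows that the sets $\Omega_{QQ'}$ have bounded overlap as $Q'$ varies. Next, the $\beta$ component of \eqref{geo} and \eqref{sbound} give
\[
|\partial_\beta\varphi(\xi_1)-\partial_\beta\varphi(\xi_2)|\le16\delta L|\xi_1-\xi_2|+128\mu .
\]
Insert this in \eqref{lower} and use $16\delta L^2\le\frac12$ to get
\[
|\xi_1-\xi_2|\le256L(|\alpha_1-\alpha_2|+\mu).
\]
Let $\Omega=\bigcup_{Q'}\Omega_{QQ'}$. As $\Sigma$ is $2$-Lipschitz on $O$, the set $\Lambda=\Sigma(\Omega)\subset B(0,1)$ satisfies \eqref{graph} with $L'=512L$.

\emph{Step 3: the uncertainty principle.} Let $f\in L^2(\Omega)$ and $v=\eta((t-t_Q)/\rho)\,\calE f$, where $t_Q$ is the first coordinate of $x_Q$. Then $|v|\ge|\calE f|$ on $Q$, and $\|v\|_{L^2}^2\les\rho\|f\|_{L^2}^2$ by Plancherel in $(s,y)$. Since $\rho^{-1}\le\mu$, the Fourier support of $v$ lies in $\Lambda_\mu$. Lemma \ref{UP} gives
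\[
\sum_{x\in Q}|\calE f(x)|^2\les\rho\,\mu^{d+1-\epsilon}\|f\|_{L^2}^2=r^{-\frac d2+O(\epsilon)}\|f\|_{L^2}^2 .
\]
By duality, $\int_\Omega|\tilde g_Q|^2\les r^{-\frac d2+O(\epsilon)}\|g_Q\|_{\ell^2}^2$. With the bounded overlap from Step 2, this is \eqref{goal}.
\end{proof}

\section{Main argument}\label{sma}

Theorem \ref{mainT} is a consequence of the following bound for level sets.

\begin{prop}\label{level}
Let $f_1,\dots,f_k$ be supported in $B(0,c)$, with $\|f_j\|_{L^2}=1$, and let $\lambda_1,\dots,\lambda_k>0$. If $X\subset\Z^n$ is finite and $|\calE_jf_j|\ge\lambda_j$ on $X$ for all $j$, then
\[
|X|\les(\lambda_1\cdots\lambda_k)^{-p(k)-O(\epsilon)} .
\]
\end{prop}

Indeed, we choose $\epsilon$ so that $p(k)+O(\epsilon)<p$. Since $|\calE_jf_j|\le\|f_j\|_{L^1}\le1$, summing over dyadic $\lambda_1,\dots,\lambda_k\le1$ gives
\[
\sum_{x\in\Z^n}\prod_{j=1}^k|\calE_jf_j(x)|^p\les\sum_{\lambda_1,\dots,\lambda_k}(\lambda_1\cdots\lambda_k)^{p-p(k)-O(\epsilon)}\les1 .
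\]
Replacing $f_j$ by $e^{ix_0\cdot\Sigma_j}f_j$ gives the same bound for the sum over $x_0+\Z^n$. Integrating over $x_0\in[0,1]^n$ yields \eqref{MRE} for functions supported in $B(0,c)$, which suffices by Section \ref{tdg}. It remains to prove Proposition \ref{level}.

\subsection{The Tomas--Stein argument on sheets}

\begin{prop}\label{TS}
If a finite set $X$ is a disjoint union of $B\ge1$ sheets, then $\gamma_1(X)\les B^{\frac2{d+2}+O(\epsilon)}$.
\end{prop}

\begin{proof}
Let $h$ be supported in $X$; we must bound $\calB(h,h)$. Let $r_0\ge1$ be a power of $2$ comparable to $B^{\frac2{d+2}}$. For a dyadic interval $I$, let $h_I$ be the restriction of $h$ to $\{t\in I\}$. Call two dyadic intervals of the same length close if they are equal or adjacent. The $(t,t')$ plane is the disjoint union of squares $I\times I'$ of two kinds:
\begin{itemize}
\item[(a)] $I$ and $I'$ have length $r_0$ and are close;
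\item[(b)] $I$ and $I'$ have length $r\ge r_0$ and are not close, but their parents are.
\end{itemize}
Each $I$ occurs in $O(1)$ squares.

In case (a), Cauchy--Schwarz and Lemma \ref{energy} ii) give $|\calB(h_I,h_{I'})|\les r_0\|h_I\|_{\ell^2}\|h_{I'}\|_{\ell^2}$. In case (b) we have $r\le|t-t'|\le4r$ on $I\times I'$. Split $h_I$ and $h_{I'}$ among the $B$ sheets and apply Proposition \ref{disp} to each pair. By Cauchy--Schwarz in the index of the sheet,
\[
|\calB(h_I,h_{I'})|\les B\,r^{-\frac d2+O(\epsilon)}\|h_I\|_{\ell^2}\|h_{I'}\|_{\ell^2}.
\]
Summing over the squares of each size, and then over dyadic $r\ge r_0$, we obtain
\[
\gamma_1(X)\les r_0+B\,r_0^{-\frac d2+O(\epsilon)}\les B^{\frac2{d+2}+O(\epsilon)} .\qedhere
\]
\end{proof}

\subsection{Moving the level set into a cube}
The next observation turns the loss $R^\epsilon$ of Corollary \ref{cover} into a loss of $|X|^{3\epsilon}$. This is why no $\epsilon$-removal theorem is needed.

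\begin{lema}\label{comp}
Let $X\subset\Z^n$ have $m\ge1$ points. There is a bijection $x\mapsto x^*$ from $X$ onto a set $X^*\subset\Z^n\cap[0,m^3)^n$ such that $\gamma_j(Y)\le\gamma_j(Y^*)+O(1)$ for all $Y\subset X$ and all $j$.
\end{lema}

\begin{proof}
In each coordinate, list the values taken on $X$ in increasing order. Move the first value to $0$, and shorten to $m^2$ every gap between consecutive values that exceeds $m^2$. This defines $x^*$. For $x,x'\in X$, either $x^*-x'^*=x-x'$, or both differences have length at least $m^2$. In both cases \eqref{dec} gives
\[
|K_j(x-x')-K_j(x^*-x'^*)|\les m^{-1}.
\]
The matrices in question have at most $m$ rows, so Schur's test finishes the proof.
\end{proof}

\subsection{Conclusion}
We now prove Proposition \ref{level}. Let $m=|X|\ge1$. By the symmetry noted in Section \ref{tdg}, we may assume that $\lambda_1=\max_j\lambda_j$. By \eqref{TT} and Lemma \ref{comp},
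\begin{equation}\label{key}
\lambda_j^2|Y|\les\gamma_j(Y^*)+1\qquad\text{for all }Y\subset X\text{ and }1\le j\le k .
\end{equation}
By \eqref{key} and Lemma \ref{energy} i), every $(j,\kappa)$-transversal subset of $X^*$ has $\les\lambda_j^{-2}$ points. Corollary \ref{cover}, with $R=m^3$, provides $Y\subset X$ with $|Y|\ge m/2$ such that $Y^*$ is a disjoint union of $B$ sheets, where $1\le B\le m$ and
\[
B\les m^{2-k+3\epsilon}(\lambda_2\cdots\lambda_k)^{-2}.
\]
Now \eqref{key} with $j=1$ and Proposition \ref{TS} give $\lambda_1^2m\les B^{\frac2{d+2}}m^{O(\epsilon)}$. Raise this to the power $\frac{d+2}2$, insert the bound for $B$, and recall that $d=n-k$. We find
\[
m^{\frac{n+k-2}2-O(\epsilon)}\les\lambda_1^{-(n-k)}(\lambda_1\cdots\lambda_k)^{-2}\le(\lambda_1\cdots\lambda_k)^{-\frac{n+k}k},
\]
where the last step uses $\lambda_1^k\ge\lambda_1\cdots\lambda_k$. Since $\frac{n+k}k\cdot\frac2{n+k-2}=p(k)$, this proves Proposition \ref{level}, and with it Theorem \ref{mainT}. \qed

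\end{document}
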